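\documentclass[11pt,reqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\operatorname{ex}}
\setlist[enumerate]{label=(\roman*)}

\title{A Hall-type theorem for bipartite tilings\\ at the Zarankiewicz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Degree conditions for tiling a balanced bipartite graph with $K_{s,t}$ were obtained by Zhao \cite{Z}, Hladk\'y and Schacht \cite{HS}, and Czygrinow and DeBiasio \cite{CD1,CD2}. These results concern graphs of linear minimum degree. We prove a general theorem which reduces bipartite tiling to Hall's condition, and which also applies to sparse graphs.

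Call a balanced bipartite graph on $2n$ vertices \emph{$R$-resilient} if it still has a perfect matching whenever we delete up to $R$ edges at each vertex and equally many vertices, at most $R$, from each side. Let $s\geq 10$ and let $H$ be a bipartite graph with all degrees on one side at most $s$. We show that, subject to divisibility, every large $R$-resilient graph with $R\geq\lceil n^{1-1/s}\log^4 n\rceil$ can be tiled with $H$. Up to the logarithmic factor this is the degree at which the K\H{o}v\'ari--S\'os--Tur\'an theorem supplies a single $K_{s,t}$, and the exponent is best possible for every $s\geq10$. Tiling theorems of Moon--Moser type, of Chv\'atal type and of spectral type follow at once. We also show that the Moon--Moser condition needs an error term of this polynomial size, in contrast with the constant error term known for asymmetric minimum degrees.
\end{abstract}

\section{Introduction}

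A graph $G$ can be \emph{tiled} with a graph $H$ if $V(G)$ can be covered by vertex disjoint copies of $H$. Our host graphs $G=G[U,V]$ are bipartite and \emph{balanced}, meaning that $|U|=|V|=n$. When $H$ is an edge, the problem is settled by Hall's theorem, which we state in a symmetric form.

\begin{theorem}[Hall]\label{hall}
A balanced bipartite graph $G[U,V]$ on $2n$ vertices has a perfect matching if and only if there is an edge between any $X\subseteq U$ and $Y\subseteq V$ with $|X|+|Y|>n$.
\end{theorem}

The familiar sufficient conditions for a perfect matching, in terms of minimum degrees, degree sums, degree sequences or eigenvalues, are all quick consequences of Theorem \ref{hall}. For larger tiles such conditions have mostly been treated one at a time. Zhao \cite{Z} found the minimum degree threshold for $K_{s,s}$. The threshold for $K_{s,t}$ is due to Hladk\'y and Schacht \cite{HS} and to Czygrinow and DeBiasio \cite{CD1}, and Bush and Zhao \cite{BZ} dealt with general bipartite tiles. Let $\delta_U$ and $\delta_V$ be the minimum degrees on the two sides. Czygrinow and DeBiasio proved the following counterpart of the fact that $\delta_U+\delta_V\geq n$ forces a perfect matching.

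\begin{theorem}[Czygrinow--DeBiasio \cite{CD2}]\label{cd}
Let $s\geq2$ and $0<\lambda<1/2$, and let $n$ be a sufficiently large multiple of $s$. Every balanced bipartite graph on $2n$ vertices with $\delta_U,\delta_V\geq\lambda n$ and $\delta_U+\delta_V\geq n+3s-5$ can be tiled with $K_{s,s}$.
\end{theorem}

Our aim is a counterpart of Hall's theorem itself: we want to know how robustly a graph must contain a perfect matching before it contains a tiling with $H$. The graph must at least contain one copy of $H$, so the natural scale is set by the following theorem. Here $\ex(n,H)$ is the largest number of edges in an $H$-free graph on $n$ vertices.

\begin{theorem}[K\H{o}v\'ari--S\'os--Tur\'an \cite{KST}; F\"uredi \cite{F}; Alon--Krivelevich--Sudakov \cite{AKS}]\label{kst}
If $H$ is bipartite and all degrees on one side of $H$ are at most $s$, then $\ex(n,H)=O(n^{2-1/s})$.
\end{theorem}

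This bound is attained by $K_{s,t}$ when $t>(s-1)!$, by a theorem of Alon, R\'onyai and Szab\'o \cite{ARS}, and even for some $t$ exponential in $s$, by a theorem of Bukh \cite{Bu}. So a subgraph with degrees of order $n^{1-1/s}$ may be useless for tiling. This suggests the following definition, which combines local resilience in the sense of Sudakov and Vu \cite{SV} with the deletion of a few vertices.

\begin{definition}
A balanced bipartite graph $G[U,V]$ is \emph{$R$-resilient} if $G-F-U_0-V_0$ has a perfect matching for every set of edges $F$ with $\Delta(F)\leq R$ and all $U_0\subseteq U$, $V_0\subseteq V$ with $|U_0|=|V_0|\leq R$.
\end{definition}

Our main result is that resilience at the scale of Theorem \ref{kst} is enough, up to a logarithmic factor. If $H$ has classes of sizes $a,b\geq1$, we call $n$ \emph{admissible} if $a+b$ divides $n$, or if $a=b$ and $a$ divides $n$. For connected $H$ this is necessary for a tiling.

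\begin{theorem}\label{main}
Let $s\geq10$ and let $H$ be a bipartite graph with all degrees on one side at most $s$. Let $n$ be admissible and sufficiently large, and let
$$R=\lceil n^{1-1/s}\log^4n\rceil.$$
Then every $R$-resilient balanced bipartite graph on $2n$ vertices can be tiled with $H$.
\end{theorem}

Since $s$ is only an upper bound on the degrees, the theorem covers every bipartite $H$. The host graph may be sparse, its degrees may be very uneven, and a set of size $n/2$ may have only $n/2+O(R)$ neighbors. Resilience is about as easy to verify as Hall's condition, and we give three examples.

\begin{corollary}\label{cor}
Let $s,H,n,R$ be as in Theorem \ref{main}. A balanced bipartite graph $G[U,V]$ on $2n$ vertices can be tiled with $H$ if one of the following holds.
\begin{enumerate}
\item $\deg(u)+\deg(v)\geq n+3R$ for all non-adjacent $u\in U$ and $v\in V$.
\item With $u_1,\dots,u_n$ and $v_1,\dots,v_n$ listed in order of non-decreasing degree, $\deg(u_i)\geq i+2R$ or $\deg(v_j)\geq j+2R$ whenever $i,j\geq1$ and $i+j=n-R+1$.
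\item $G$ is $d$-regular and its second largest eigenvalue is at most $d-6R$.
\end{enumerate}
\end{corollary}

Conditions (i) and (ii) are versions of the conditions of Moon and Moser \cite{MM} and of Chv\'atal \cite{Ch}. In view of Theorem \ref{cd}, one might expect a constant error term to suffice in (i). It does not.

\begin{proposition}\label{example}
Let $t\geq s\geq2$ and suppose that $k=\lfloor \ex(n,K_{s,t})/(4n)\rfloor\geq1$. There is a balanced bipartite graph $G[U,V]$ on $2n$ vertices with a vertex in no copy of $K_{s,t}$, such that $\deg(u)+\deg(v)\geq n+k-1$ for all non-adjacent $u\in U$ and $v\in V$. This graph is $\lfloor (k-1)/3\rfloor$-resilient.
\end{proposition}

For $t>(s-1)!$ we have $k=\Omega(n^{1-1/s})$. Thus Theorem \ref{main} and Corollary \ref{cor}(i) are best possible up to the logarithmic factor, for every $s\geq10$.

When $R$ is linear in $n$, resilience is a bipartite form of the robust expansion of K\"uhn, Osthus and Treglown \cite{KOT}. The closest earlier result is that of Knox and Treglown \cite{KT}, who embedded spanning bipartite graphs of bounded degree and small bandwidth in dense robust expanders. Letzter, Methuku and Sudakov \cite{LMS} used robust expanders to find almost perfect bipartite tilings of dense regular graphs. Both proofs rely on the Regularity Lemma and need linear degrees. The sparse blow-up lemmas of Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP} allow smaller degrees, but they work inside a random or strongly pseudorandom graph. Our proof uses neither regularity nor pseudorandomness.

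\section{Degree Conditions and Extremal Examples}

\subsection{Checking resilience}

We begin by restating resilience in the language of Theorem \ref{hall}.

\begin{fact}\label{cut}
Let $0\leq R<n$ be an integer. Then $G[U,V]$ is $R$-resilient if and only if $\Delta(G[X,Y])>R$ for all nonempty $X\subseteq U$ and $Y\subseteq V$ with $|X|+|Y|>n-R$.
\end{fact}

\begin{proof}
If $G-F-U_0-V_0$ has no perfect matching, then Theorem \ref{hall} gives nonempty $X,Y$ with $|X|+|Y|>n-R$ such that all edges between them lie in $F$. Conversely, suppose $X,Y$ are nonempty, $|X|+|Y|>n-R$ and $\Delta(G[X,Y])\leq R$. Delete the edges of $G[X,Y]$, and delete $\max\{0,n+1-|X|-|Y|\}\leq R$ vertices from each of $U\setminus X$ and $V\setminus Y$. No perfect matching remains.
\end{proof}

The next lemma shows that Corollary \ref{cor} follows from Theorem \ref{main}.

\begin{lemma}\label{conditions}
Let $R$ be a positive integer with $n\geq3R$. Each of the conditions in Corollary \ref{cor} implies that $G$ is $R$-resilient. For condition (i) this also holds when $R=0$.
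\end{lemma}

\begin{proof}
Suppose $G$ is not $R$-resilient. By Fact \ref{cut} there are nonempty $X,Y$ with $\Delta(G[X,Y])\leq R$, and by shrinking them we may assume that $i=|X|$ and $j=|Y|$ satisfy $i+j=n-R+1$. By symmetry let $i\leq j$, so that $j>n/3\geq R$. For all $u\in X$ and $v\in Y$ we have
$$\deg(u)\leq n-j+R=i+2R-1\quad\text{and}\quad\deg(v)\leq j+2R-1.$$
So (ii) fails. Since $j>R$, some such $u$ and $v$ are non-adjacent, and (i) fails too.

Suppose (iii) holds, and let $\lambda\geq0$ be the second eigenvalue. Then $6R\leq d\leq i+2R$, so $\lambda\leq d\leq2i$. The expander mixing lemma gives
$$e(X,Y)\geq\frac{dij}{n}-\frac{\lambda}{n}\sqrt{ij(n-i)(n-j)}\geq\frac{ij}{n}\left(d-\lambda-\frac{\lambda R}{i}\right)\geq\frac{4Rij}{n}>Ri.$$
This contradicts $\Delta(G[X,Y])\leq R$.
\end{proof}

\subsection{Tightness of the exponent}

\begin{proof}[Proof of Proposition \ref{example}]
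An extremal $K_{s,t}$-free graph on $n$ vertices has a bipartite subgraph with at least half of its edges, and hence a bipartite subgraph $G^*$ of minimum degree at least $2k$. Place the classes of $G^*$ inside disjoint $n$-sets $U$ and $V$. Choose a vertex $u_0\in U$ of $G^*$ and a set $B$ of $k$ of its neighbors. Let $G$ consist of the edges of $G^*$ which meet $B$, together with all edges between $U\setminus\{u_0\}$ and $V\setminus B$.

We have $N_G(u_0)=B$. A copy of $K_{s,t}$ through $u_0$ would thus have one class inside $B$ and would lie in $G^*$, so there is none. Now let $u\in U$ and $v\in V$ be non-adjacent. If $u=u_0$, then $v\notin B$ and their degree sum is $k+(n-1)$. Otherwise $v\in B$ and their degree sum is at least $(n-k)+2k$. Resilience follows from Lemma \ref{conditions}.
\end{proof}

\section{Fractional Tilings}

From now on $s,H,n,R$ are as in Theorem \ref{main} and $G[U,V]$ is $R$-resilient. In particular $\delta(G)>R$. Asymptotic notation refers to $n\to\infty$, with constants depending only on $H$ and $s$. Set
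$$\tau=\lceil\log^3n\rceil,\qquad \rho=n^{-1/s}\log^{1/2}n,\qquad D=n^{0.45},\qquad\kappa=n^{-0.44},\qquad\eta=n^{-0.21}.$$
Since $s\geq10$,
\begin{equation}\label{parameters}
R\geq n^{0.9}\log^4n,\qquad\rho^sn\geq\log^5n,\qquad\tau\rho n=o(R).
\end{equation}

Let one class of $H$ be $[a]=\{1,\dots,a\}$, and let $S_1,\dots,S_b\subseteq[a]$ be the neighborhoods of the vertices in the other class, where $|S_i|\leq s$. By adding edges to $H$ we may assume that every $S_i$ has size $s'=\min\{s,a\}$. Let $h=a+b$.

\subsection{Idea of the Proof}

We embed only the class $[a]$ of each tile in advance. Each of the other $b$ vertices receives a list of $2\tau$ possible images, and Hall's theorem selects from the lists at the end. The proof of the Blow-up Lemma \cite{KSS} also ends with a matching, but at our density the lists can only have polylogarithmic size.

\begin{definition}
A \emph{slot} is a set of $2\tau$ vertices of $U$, partitioned into $\tau$ pairs called its \emph{couples}. A \emph{frame} $e$ consists of an ordered set $A(e)=\{v_1,\dots,v_a\}\subseteq V$, called its \emph{core}, and slots $N_1,\dots,N_b$ such that $v_j$ is adjacent to every vertex of $N_i$ whenever $j\in S_i$. The slots may overlap or coincide, and are always counted with multiplicity.
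\end{definition}

Distinct representatives of the slots of a frame form a copy of $H$ together with its core. The \emph{load} of $e$ on a vertex is defined by
$$\ell_e(v)=\frac{\one[v\in A(e)]}{a}\quad(v\in V),\qquad\ell_e(u)=\frac{|\{i:u\in N_i\}|}{2\tau b}\quad(u\in U).$$
The loads sum to $1$ on each side. We say that $e$ \emph{uses} a pair of vertices if the pair is a couple of $e$, or if it consists of a core vertex and any other vertex of $e$. A \emph{weighting} assigns a weight $x_e\geq0$ to each frame. It defines a symmetric $U\times U$ matrix $P$ by
$$P(u,u')=\frac1{2\tau b}\sum_ex_e\,\bigl|\{i:uu'\text{ is a couple of the $i$th slot of }e\}\bigr|.$$
In this section we prove the following.

\begin{theorem}\label{fractional}
There is a weighting such that
\begin{enumerate}
\item $\sum_ex_e\ell_e(w)=1$ for every $w\in U\cup V$;
\item the frames which use any given pair have total weight at most $\kappa$;
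\item every function $g:U\to\mathbb R$ satisfies
$$\sum_{u,u'\in U}P(u,u')|g(u)-g(u')|\geq n^{-1.2}\sum_{u,u'\in U}|g(u)-g(u')|.$$
\end{enumerate}
\end{theorem}

For such a weighting, $P$ is doubly stochastic with entries at most $\kappa$.

In Section \ref{rounding} we sample frames with disjoint cores from this weighting, and independently do the same with $U$ and $V$ exchanged. If each slot is shared equally among its vertices outside the cores, every such vertex receives $1+o(1)$ in total. The errors must then be corrected by shifting weight along couples. They are much too large for the weak expansion in (iii) to absorb directly. However, averaging once with $P$ makes them polynomially small, and (iii) deals with what remains.

\subsection{Preliminary Lemmas}

In this subsection $\Gamma$ is any graph on $U\cup V$, not necessarily bipartite, with $\Delta(\Gamma)\leq D$. A frame \emph{avoids} $\Gamma$ if it uses no edge of $\Gamma$. We find such frames by dependent random choice, the method behind Theorem \ref{kst} (see \cite{AKS,FS}).

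\begin{lemma}\label{drc}
Let $J\subseteq G-\Gamma$. Let $B\subseteq V$ be a set of at least $n^{0.7}$ vertices, each of degree at least $\rho n$ in $J$.
\begin{enumerate}
\item There are an $a$-set $A\subseteq B$ and slots $N(T)$, one for each $T\subseteq A$ with $1\leq|T|\leq s$, with the following properties. The slot $N(T)$ lies in the common neighborhood of $T$ in $J$. No edge of $\Gamma$ lies inside $A$, joins $A$ to one of these slots, or is one of their couples.
\item Suppose also that $|B|\geq n^{0.9}$, and that every vertex of $B$ has at least $\rho|X|$ $J$-neighbors in a set $X\subseteq U$ with $|X|\geq\rho n$. Then we may require that $N(T)\subseteq X$ whenever $|T|\leq s-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(X_1,s_1)=(U,s)$ and $(X_2,s_2)=(X,s-1)$, and let $k=1$ in (i) and $k=2$ in (ii). For $j\leq k$ choose $J_j\subseteq J[X_j,B]$ in which every vertex of $B$ has degree exactly $d_j=\lceil\rho|X_j|\rceil$. Then $d_j\geq n^{0.8}$ and $d_j\rho^{s_j-1}\geq\log^5n$. Put $\ep=(\log n)^{-1/s}$, so that $\ep\rho\geq n^{-0.1}$.

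Choose $v\in B$ uniformly at random. For each $j\leq k$ choose two independent uniform $J_j$-neighbors $u_j,u_j'$ of $v$, and call these $2k$ vertices the \emph{centers}. Let $Y$ be the set of vertices of $B$ adjacent to all the centers, each in its own graph $J_j$. Finally choose $v_1,\dots,v_a\in Y$ independently and uniformly.

Fix a center $u$, belonging to $J_j$, and condition on some of the other centers. Let $Y'\subseteq B$ be their common neighborhood, and let $c(w)$ be the number of $J_j$-neighbors of $w\in X_j$ in $Y'$. As the degrees on $B$ are equal, $v$ is uniform on $Y'$. Hence
\begin{equation}\label{center}
\Prob(u=w)=\frac{c(w)}{d_j|Y'|},\qquad\Prob\bigl(c(u)<\ep\rho|Y'|\bigr)\leq\ep.
\end{equation}
Exposing the centers one by one, we get $|Y|\geq(\ep\rho)^{2k}|B|\geq n^{1/2}$ with probability $1-o(1)$.

For each $j\leq k$ and each sequence $T$ of $i$ vertices of $B$, where $1\leq i\leq s_j$, fix a maximal family of disjoint non-edges of $\Gamma$ in the common $J_j$-neighborhood of $T$. If the family has at least $\tau$ pairs, let $\tau$ of them form a slot $N_j(T)$ and put $C_j(T)=\emptyset$. Otherwise let $C_j(T)$ be the union of the pairs, so that $|C_j(T)|<2\tau$.

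Now let $T$ be the subsequence of $v_1,\dots,v_a$ in $i$ given positions. With probability $1-O(D/d_j)=1-o(1)$, the centers $u_j,u_j'$ are distinct and not adjacent in $\Gamma$. In that case, if $N_j(T)$ is undefined, then by maximality one of them lies in $C_j(T)$. Let $u$ be either of the two and condition on all the other centers. Given $u=w$, each possible sequence $T$ has probability $c(w)^{-i}$. So \eqref{center} gives
$$\Prob(u\in C_j(T))\leq\ep+|Y'|^i\cdot2\tau\cdot\frac{(\ep\rho|Y'|)^{1-i}}{d_j|Y'|}\leq\ep+\frac{2\tau\log n}{\log^5n}=o(1).$$
Thus with probability $1-o(1)$ all the required slots are defined.

A member of $T$ has no $\Gamma$-neighbor in $N_j(T)$, because $J$ and $\Gamma$ share no edge. Given the centers, a vertex $v_l$ in any other position is independent of $T$, so it has a $\Gamma$-neighbor in $N_j(T)$ with probability $O(\tau D/|Y|)$. The same bound holds for the probability that two of the $v_l$ are equal or adjacent in $\Gamma$. This bound is $o(1)$ when $|Y|\geq n^{1/2}$. So $A=\{v_1,\dots,v_a\}$ is as required with probability $1-o(1)$, where we use $N_2(T)$ if $k=2$ and $|T|\leq s-1$, and $N_1(T)$ otherwise.
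\end{proof}

The next lemma converts perfect matchings into an exact fractional tiling. As is usual for fractional tilings (see, for instance, \cite{KM}), we start from Farkas' lemma.

\begin{lemma}\label{lp}
Let $G_0=G-U_0-V_0$, where $|U_0|=|V_0|\leq R$. There is a weighting, supported on frames of $G_0$ which avoid $\Gamma$, such that $\sum_ex_e\ell_e(w)=1$ for every $w\in V(G_0)$.
\end{lemma}

\begin{proof}
Suppose not. Farkas' lemma gives $f:V(G_0)\to\mathbb R$ with $\sum_wf(w)<0$ and $\sum_w\ell_e(w)f(w)\geq0$ for every frame $e$ of $G_0$ which avoids $\Gamma$. After adding a positive constant to $f$, we have $\sum_wf(w)=0$ and all the latter sums are positive. Let the \emph{cost} of an edge be $c(uv)=f(u)+f(v)$.

Consider an $a$-set $A$ with a slot $N(T)$ for each $s'$-subset $T$, such that every ordering of $A$ gives a frame of $G_0$ avoiding $\Gamma$. Averaging over the orderings shows that
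\begin{equation}\label{positive}
\E\,c(uv)>0,
\end{equation}
where $T$ is a uniform $s'$-subset of $A$, and then $v\in T$ and $u\in N(T)$ are uniform and independent. Note that $v$ is uniform on $A$. We will use \eqref{positive} three times.

We work in $G_1=G_0-\Gamma$, which has minimum degree at least $R-D$ by resilience. Let $r=\lceil2\rho n\rceil$ and $d=\lfloor R/4\rfloor$, so that $\tau r=o(d)$. For $v\in V\setminus V_0$ let $\psi(v)$ be the $r$th smallest cost of an edge at $v$, and let $B_0=\{v:\psi(v)\leq0\}$.

First, $|B_0|<r$. Otherwise Lemma \ref{drc}(i), applied to $B_0$ and the edges of non-positive cost, contradicts \eqref{positive}.

Second, let $F_1$ be the set of edges $uv$ with $v\notin B_0$ and $c(uv)\leq-2\tau\psi(v)$. We claim that $\Delta(F_1)<r$. For vertices of $V$ this holds by the definition of $\psi$. Suppose that $u_0\in U$ has a set $B$ of $r$ neighbors in $F_1$. Apply Lemma \ref{drc}(i) to the $r$ cheapest edges at each vertex of $B$, leaving out those which meet $u_0$ or a $\Gamma$-neighbor of $u_0$. In each resulting slot replace one vertex by $u_0$. The frames still avoid $\Gamma$. Given $v$, the expectation in \eqref{positive} is now at most
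$$\frac{c(u_0v)}{2\tau}+\left(1-\frac1{2\tau}\right)\psi(v)<0.$$
This contradiction proves the claim.

Let $F_2$ consist of the $d$ cheapest edges at each vertex of $B_0$. Then $\Delta(F_2)\leq d$, as $|B_0|<r$. Since $D+r+2d\leq R$, resilience lets us remove $d$ perfect matchings in succession from $G_1-F_1-F_2$. Their union $Q$ is $d$-regular and has total cost $d\sum_wf(w)=0$.

Let $c^+(v)$ be the sum of the positive costs of the edges of $Q$ at $v\in V\setminus V_0$. If $v\notin B_0$, then $c^+(v)\geq(d-r)\psi(v)>0$. On the other hand, fewer than $r$ edges of $Q$ at $v$ have negative cost, and each of them has cost greater than $-2\tau\psi(v)$. So the total cost at $v$ is at least $c^+(v)/2$. It follows that some edge of $Q$ at $B_0$ has negative cost. Let $-\lambda<0$ be the least cost of such an edge, attained at $v_0\in B_0$. Since $Q$ has total cost $0$,
\begin{equation}\label{fewexpensive}
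\sum_vc^+(v)\leq2rd\lambda.
\end{equation}

Third, let $X$ be the set of the $d$ neighbors of $v_0$ in $F_2$. Every edge from $v_0$ to $X$ has cost at most $-\lambda$. Obtain $J$ from $Q$ by removing the edges of cost greater than $\lambda/a$, and the edges which meet $v_0$ or a $\Gamma$-neighbor of $v_0$. By \eqref{fewexpensive} we remove at most $2ard+(D+1)d=o(d^2)$ edges. So $(1-o(1))d^2$ edges of $J$ meet $X$, and at most $\rho dn=o(d^2)$ of them end at a vertex with fewer than $\rho|X|$ $J$-neighbors in $X$. Moreover, only $o(d)$ vertices of $V\setminus V_0$ have degree less than $d/2$ in $J$. Hence at least $d/2\geq n^{0.9}$ vertices of $V$ satisfy both degree conditions of Lemma \ref{drc}(ii).

Take $A$ from that lemma and replace one of its vertices by $v_0$. An $s'$-set not containing $v_0$ keeps its slot. To an $s'$-set $T$ containing $v_0$ we give the slot $N(T')\subseteq X$, where $T\setminus\{v_0\}\subseteq T'\subseteq A$ and $1\leq|T'|\leq s-1$. The resulting frames avoid $\Gamma$. The expectation in \eqref{positive} is at most $-\lambda/a+(1-1/a)\lambda/a<0$, a contradiction.
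\end{proof}

Our last lemma provides the connectivity needed for Theorem \ref{fractional}(iii).

\begin{lemma}\label{connect}
Let $Z\subseteq U\cup V$ with $|Z|\leq R/100$. Any two vertices of $U$ are the ends of a sequence $u_0,\dots,u_k$ of distinct vertices of $U$ with $k\leq30n/R$ and $u_1,\dots,u_{k-1}\notin Z$, such that each $u_{i-1}u_i$ is a couple of a frame which avoids $\Gamma$ and has no other vertex in $Z$.
\end{lemma}

\begin{proof}
Let $G'=G-\Gamma$. Call distinct $u,u'\in U$ \emph{linked} if $uu'\notin E(\Gamma)$ and they have at least $n^{0.7}$ common $G'$-neighbors outside $Z$. Every linked pair is a couple of a frame as required. To see this, apply Lemma \ref{drc}(i) to these common neighbors, with $J$ obtained from $G'$ by deleting the vertices of $U$ in $Z\cup\{u,u'\}\cup N_\Gamma(u)\cup N_\Gamma(u')$. Then replace one couple by $uu'$. So it suffices to find a short path of linked pairs.

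Every $u\in U$ is linked to at least $R/2$ vertices outside $Z$. Indeed, fix a set $B$ of $\lceil R/2\rceil$ $G'$-neighbors of $u$ outside $Z$. There are at least $0.9R|B|$ paths $uvu'$ in $G'$ with $v\in B$ and $u'\notin Z$. At most $n^{1.7}+D|B|=o(R|B|)$ of them end at a vertex not linked to $u$, and each $u'$ is the end of at most $|B|$ of them.

Next let $X,X'\subseteq U\setminus Z$ be disjoint, with $|X|,|X'|\geq R/2$ and $|X|+|X'|\geq n-R/10$. We show that some vertex of $X$ is linked to some vertex of $X'$. Partition $V=Y\cup Y'$ so that in $G'$ each vertex of $Y$ has at least $0.4R$ neighbors in $X$, and each vertex of $Y'$ has at least $0.4R$ neighbors in $X'$. In one of the pairs $(X,Y')$ and $(X',Y)$, both sets have size at least $R/4$ and the sizes sum to at least $n-R/20$. Indeed, if $Y$ or $Y'$ is smaller than $R/4$ we take the pair not containing it, and otherwise we take the pair with the larger sum. Say this pair is $(X,Y')$.

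By Fact \ref{cut} we can remove $\lfloor R/5\rfloor$ vertices in succession from $G[X,Y'\setminus Z]$, each of degree greater than $R$ when it is removed. So $G'[X,Y'\setminus Z]$ has at least $R^2/6$ edges, and $G'$ has at least $R^3/15$ paths $uvu'$ with $u\in X$, $v\notin Z$ and $u'\in X'$. Pairs which are not linked account for at most $n^{2.7}+Dn^2=o(R^3)$ of these paths, so there is a linked pair.

Finally let $u,u^*$ be the two given vertices. Let $X_j$ be the set of vertices reachable from $u$ in at least one and at most $j$ steps, where each step follows a linked pair to a vertex outside $Z$. Then $|X_1|\geq R/2$. Suppose no vertex of $X_{j+1}$ is linked to $u^*$. Then $X'=U\setminus(Z\cup X_{j+1})$ has at least $R/2$ vertices, and none of them is linked to a vertex of $X_j$. Hence $|X_{j+1}\setminus X_j|\geq R/10-|Z|\geq R/20$. This can happen at most $20n/R$ times. So there is a walk from $u$ to $u^*$ of length at most $30n/R$ with no inner vertex in $Z$, and we shorten it to a path.
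\end{proof}

\subsection{Proof of Theorem \ref{fractional}}

\begin{proof}
We start with the zero weighting and add weight in two stages. At any moment let $y(w)=\sum_ex_e\ell_e(w)$. Let $Z=\{w:y(w)\geq1/2\}$, and let $\Gamma$ consist of the pairs which are used by frames of total weight at least $\kappa/2$. We will keep $y\leq1$ throughout. The frames through a vertex of $V$ then have total weight $O(1)$, and each uses $O(\tau)$ pairs at that vertex. The frames through a vertex of $U$ have total weight $O(\tau)$, and each uses $O(1)$ pairs there. So at all times $\Delta(\Gamma)=O(\tau/\kappa)\leq D$.

\emph{Stage 1.} We route a flow between all pairs of $U$, a standard way to certify expansion \cite{Si}. Let $\ep=R^2/(30000n^3)$. For each ordered pair of distinct vertices of $U$ in turn, apply Lemma \ref{connect} with the current $Z$ and $\Gamma$, and add $\ep$ to the weight of each of the $k$ frames obtained.

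One such step adds total weight at most $R/(1000n^2)\leq1/n$. The whole stage adds total weight $\sigma\leq R/1000$, so $|Z|\leq4\sigma\leq R/100$ throughout. After a vertex enters $Z$ it gains load only as the end of a sequence, and so gains at most $2n\ep=o(1)$ more. Thus $y\leq1$. By the triangle inequality along each sequence,
$$\ep\sum_{u,u'}|g(u)-g(u')|\leq\tau b\sum_{u,u'}P(u,u')|g(u)-g(u')|.$$
By \eqref{parameters} we have $\ep/(\tau b)\geq n^{-1.2}$. So (iii) holds, and it persists when more weight is added.

\emph{Stage 2.} Let $y_0$ be the value of $y$ after Stage 1. It sums to $\sigma$ on each side. Partition $[0,\sigma)$ into half-open intervals of lengths $y_0(u)$, $u\in U$, and again into half-open intervals of lengths $y_0(v)$, $v\in V$. Choose $\theta\in[0,1)$ uniformly, and let $U_0$ and $V_0$ consist of the vertices whose intervals meet $\theta+\mathbb Z$. Then $|U_0|=|V_0|\leq R$, and each vertex $w$ lies in $U_0\cup V_0$ with probability $y_0(w)$.

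Averaging the weightings of Lemma \ref{lp} over $\theta$, we obtain a weighting with loads $1-y_0(w)$, supported on frames which avoid the current $\Gamma$. Add $1/n$ times this weighting and update $\Gamma$. After $n$ such steps (i) holds.

In both stages, one step adds weight $O(\tau/n)\leq\kappa/2$ to the frames using a given pair, and adds none if the pair is already in $\Gamma$. This gives (ii).
\end{proof}

\section{Perfect Tilings}\label{rounding}

\subsection{The Random Greedy Process}

All matrices below are real and symmetric, of dimension at most $n$; scalars count as $1\times1$ matrices. We write $\|M\|$ for the operator norm and $\preceq$ for the positive semidefinite order. An event holds \emph{with very high probability} if it fails with probability $n^{-\omega(1)}$. We need the matrix version of Freedman's inequality.

\begin{theorem}[Tropp \cite{T}]\label{freedman}
Let $X_1,\dots,X_m$ be a martingale difference sequence of symmetric matrices of dimension at most $n$, with $\|X_i\|\leq K$. Let $\Sigma=\sum_i\E(X_i^2\mid\mathcal F_{i-1})$. For all $t,\nu>0$,
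$$\Prob\Bigl(\Bigl\|\sum_iX_i\Bigr\|\geq t\text{ and }\|\Sigma\|\leq\nu\Bigr)\leq2n\exp\left(-\frac{t^2/2}{\nu+Kt/3}\right).$$
\end{theorem}

Fix a weighting from Theorem \ref{fractional} and an integer $m\leq n/h+1$. Let $W_0=V$. Given $W_i$, choose $e_{i+1}$ among the frames with core in $W_i$, with probability proportional to its weight, and put $W_{i+1}=W_i\setminus A(e_{i+1})$. For $i\leq m$ we have $p_i:=|W_i|/n=1-ai/n\geq1/(2h)$.

This is a weighted form of the random greedy matching process (see, for instance, \cite{Sp}). We show that $W_i$ behaves like a binomial random set, and that $e_1,\dots,e_m$ behave like independent samples. For a set $W$, let $W(p)$ be the random subset containing each element independently with probability $p$.

\begin{lemma}\label{greedy}
With very high probability the process runs for $m$ steps. Moreover, let $\kappa\leq\beta\leq\log^{-2}n$.
\begin{enumerate}
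\item Let $z\geq1$ and let $g=\sum_jg_j$ be a matrix-valued function on the subsets of $V$. Suppose that $g_j(W)$ depends only on $W\cap Z_j$, where $|Z_j|\leq z$, and that $0\preceq g_j(W)\preceq M_j$ for all $W$. Suppose also that
$$\Bigl\|\sum_jM_j\Bigr\|\leq1\quad\text{and}\quad\Bigl\|\sum_{j:\,v\in Z_j}M_j\Bigr\|\leq\beta\text{ for all }v\in V.$$
Then with very high probability $\|g(W_k)-\E g(V(p_k))\|=O(z^2\sqrt\beta\log n)$ for all $k\leq m$.
\item Assign to each frame a matrix $0\preceq Y_e\preceq\beta I$, and let $\overline Y=\sum_ex_eY_e$. Suppose that
$$\|\overline Y\|\leq1\quad\text{and}\quad\Bigl\|\sum_{e:\,v\in A(e)}x_eY_e\Bigr\|\leq\beta\text{ for all }v\in V.$$
Then with very high probability $\bigl\|\sum_{i=1}^mY_{e_i}-\frac mn\overline Y\bigr\|=O(\sqrt\beta\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
$$d_v(W)=\frac1a\sum_{e:\ v\in A(e)\subseteq W\cup\{v\}}x_e,\qquad\ep_i=\max_{v\in V}|d_v(W_i)-p_i^{a-1}|.$$
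Then $\E d_v(V(p))=p^{a-1}$ and $\ep_0=0$. Halt the process, and freeze all martingales, as soon as $\ep_i>\frac12(2h)^{1-a}$. Until then the available frames have total weight
\begin{equation}\label{available}
\sum_{v\in W_i}d_v(W_i)=n\bigl(p_i^a+O(\ep_i)\bigr),
\end{equation}
and this weight is at least $np_i^a/2$. So, given the past, the next core $A$ satisfies
\begin{equation}\label{marginals}
\Prob(v\in A)=\frac a{|W_i|}+O\left(\frac{\ep_i}n\right),\qquad\Prob(v,v'\in A)=O\left(\frac\kappa n\right)
\end{equation}
for all distinct $v,v'\in W_i$.

(i) Fix $k\leq m$. For $i\leq k$ let $\Psi_i(W)=\E g(W(p_k/p_i))$. Then $\Psi_0(W_0)=\E g(V(p_k))$ and $\Psi_k(W_k)=g(W_k)$. Like $g$, the function $\Psi_i$ is a sum whose $j$th term depends only on $W\cap Z_j$ and lies between $0$ and $M_j$.

Condition on the first $i<k$ steps, and let $A'=W_i(a/|W_i|)$. Since $1-a/|W_i|=p_{i+1}/p_i$, we have
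$$\Psi_i(W_i)=\E\,\Psi_{i+1}(W_i\setminus A'),\qquad\Psi_{i+1}(W_{i+1})=\Psi_{i+1}(W_i\setminus A).$$
By \eqref{marginals}, each of $A\cap Z_j$ and $A'\cap Z_j$ has more than one element with probability $O(z^2\kappa/n)$. Comparing the probabilities of the singletons, we see that the total variation distance between these two random sets is $O((z\ep_i+z^2\kappa)/n)$. Since $\|\sum_jM_j\|\leq1$, the conditional expectation of $\Psi_{i+1}(W_{i+1})-\Psi_i(W_i)$ has norm $O((z\ep_i+z^2\kappa)/n)$.

To bound the fluctuations, let $\Delta=\Psi_{i+1}(W_i\setminus A)-\Psi_{i+1}(W_i)$ and $M(A)=\sum_{v\in A}\sum_{j:\,v\in Z_j}M_j$. Only the terms with $Z_j\cap A\neq\emptyset$ contribute to $\Delta$, so $\Delta=\Delta_1-\Delta_2$ with $0\preceq\Delta_1,\Delta_2\preceq M(A)\preceq a\beta I$. Hence $\|\Delta\|\leq a\beta$ and
$$\Delta^2\preceq2\Delta_1^2+2\Delta_2^2\preceq4a\beta M(A).$$
By \eqref{marginals}, $\|\E M(A)\|=O(z/n)$. So Theorem \ref{freedman} applies to the differences $\Delta-\E\Delta$ with $K=O(\beta)$, $\nu=O(z\beta)$ and $t=\sqrt{z\beta}\log n$. We conclude that with very high probability, for every $k$ which the process reaches,
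\begin{equation}\label{track}
\|g(W_k)-\E g(V(p_k))\|\leq\sqrt{z\beta}\log n+O\Bigl(z^2\kappa+\frac zn\sum_{i<k}\ep_i\Bigr).
\end{equation}

Each function $d_v$ satisfies the hypotheses with $z=a$ and $\beta=\kappa$. For these functions \eqref{track} gives $\ep_k=O(\sqrt\kappa\log n+\frac1n\sum_{i<k}\ep_i)$. By induction on $k$,
$$\ep_k\leq O(\sqrt\kappa\log n)(1+O(1/n))^k=O(\sqrt\kappa\log n).$$
So with very high probability the process is never halted. Substituting this bound in \eqref{track} proves (i).

(ii) Apply (i) to $g(W)=\sum_{e:\,A(e)\subseteq W}x_eY_e$, for which $\E g(V(p))=p^a\overline Y$, and divide by \eqref{available}. With very high probability, for every $i<m$,
$$\bigl\|\E(Y_{e_{i+1}}\mid\mathcal F_i)-\overline Y/n\bigr\|=O\bigl(n^{-1}\sqrt\beta\log n\bigr).$$
Since $Y_e^2\preceq\beta Y_e$, on this event the sum of the conditional variances has norm $O(\beta)$. Theorem \ref{freedman} with $t=\sqrt\beta\log n$ completes the proof.
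\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Since $n$ is admissible, there are integers $m_1,m_2$, each within $1$ of $n/h$, with
$$am_1+bm_2=am_2+bm_1=n.$$
Run the random greedy process for $m_1$ steps. Theorem \ref{fractional} and Lemma \ref{greedy} also hold with $U$ and $V$ exchanged. Run this second process for $m_2$ steps, independently of the first. The cores of the first process lie in $V$ and those of the second lie in $U$, so all the cores are disjoint.

Let $W\subseteq U$ be the set of vertices in no core, and let $\mathcal N$ be the family of slots of the first process. Then $|W|=|\mathcal N|=bm_1$, and $W$ is independent of $\mathcal N$. We show that with very high probability $W$ is a system of distinct representatives of $\mathcal N$. By symmetry the same then holds on the side $V$, and the cores together with the representatives tile $G$ with $H$.

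Let $q=|W|/n=b/h+o(1)$, and let $\deg_{\mathcal N}(u)$ be the number of slots containing $u$. Share each slot equally among its vertices in $W$, so that $u\in W$ receives
$$\sigma(u)=\sum_{N\in\mathcal N:\,u\in N}\frac1{|N\cap W|}.$$
Put $\sigma=0$ on $U\setminus W$. For $X\subseteq W$, let $k(X)$ be the number of couples in $\mathcal N$ with one vertex in $X$ and one in $W\setminus X$, and let
$$\gamma(X)=\sum_{u\in X,\,u'\in W\setminus X}P(u,u').$$
Here $P$ is the matrix of the first weighting. Let $I_W$ be the diagonal matrix with diagonal $\one_W$.

\begin{claim}\label{events}
With very high probability the following hold.
\begin{enumerate}
\item $\deg_{\mathcal N}(u)=(2q+o(1))\tau$ for all $u\in U$, and $|N\cap W|=(2q+o(1))\tau$ for all $N\in\mathcal N$.
\item Every coordinate of $P\one_W$ and of $P\sigma$ is within $\eta$ of $q$.
\item $\|PI_WP-qP^2\|\leq\eta$.
\item $k(X)/(2\tau)\geq q\gamma(X)/2-\eta|X|$ for all $X\subseteq W$.
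\end{enumerate}
\end{claim}

\begin{proof}
Throughout, Lemma \ref{greedy}(i) is applied to the second process and Lemma \ref{greedy}(ii) to the first. By independence we may condition on either process while applying the lemma to the other. Note that $\sqrt\kappa\log^Cn=o(\eta)$ for every constant $C$.

(i) Take $\beta=1/\tau$. Apply Lemma \ref{greedy}(ii) with $Y_e=\ell_e(u)$. Its last hypothesis holds because a frame which contains both $u$ and $v\in V$ uses the pair $uv$. Then condition on $\mathcal N$ and apply Lemma \ref{greedy}(i), with $z=1$, to $|N\cap W|/(2\tau)$ for each $N\in\mathcal N$. In both cases the error is $O(\tau^{-1/2}\log n)=o(1)$.

(ii) Fix $w\in U$. The estimate for $(P\one_W)(w)$ is Lemma \ref{greedy}(i) with $z=1$ and $\beta=\kappa$. Next, Lemma \ref{greedy}(ii) with $Y_e=\sum_uP(w,u)\ell_e(u)$ and $\beta=\kappa$ gives
\begin{equation}\label{smoothdegree}
\frac1{2\tau}\sum_uP(w,u)\deg_{\mathcal N}(u)=q+o(\eta).
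\end{equation}
Condition on a family $\mathcal N$ for which \eqref{smoothdegree} holds and all degrees are at most $4\tau$. Let $g_N(W)$ be the average of $P(w,\cdot)$ over $N\cap W$, or $0$ if this set is empty. Then $(P\sigma)(w)=\sum_Ng_N(W)$. We have $g_N\leq M_N:=\sum_{u\in N}P(w,u)$. Also $\sum_NM_N\leq4\tau$, and $\sum_{N\ni u}M_N\leq8\tau^2\kappa$ for every $u$. By the symmetry among the vertices of $N$,
$$\E g_N(U(q))=\bigl(1-(1-q)^{2\tau}\bigr)\frac{M_N}{2\tau},$$
and these expectations sum to $q+o(\eta)$ by \eqref{smoothdegree}. Now apply Lemma \ref{greedy}(i) to $\sum_Ng_N/(4\tau)$, with $z=2\tau$ and $\beta=2\tau\kappa$.

(iii) Let $P_u$ be the column of $P$ at $u$. Then $PI_WP=\sum_{u\in W}P_uP_u^{\mathsf T}$, $\|P^2\|=1$ and $\|P_u\|_2^2\leq\kappa$. Apply Lemma \ref{greedy}(i) with $z=1$ and $\beta=\kappa$.

(iv) We follow the approach to graph sparsification of Spielman and Srivastava \cite{SS}. Condition on a set $W$ for which the estimate on $P\one_W$ holds. For a frame $e$ define the $W\times W$ matrix
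$$L_e=\frac1{2\tau b}\sum(\one_u-\one_{u'})(\one_u-\one_{u'})^{\mathsf T},$$
where the sum runs over the couples $uu'\subseteq W$ of the $b$ slots of $e$. Then $L=\sum_ex_eL_e$ equals $Q-P'$, where $P'$ is the restriction of $P$ to $W\times W$ and $Q$ is diagonal with entries within $\eta$ of $q$. Let $\Lambda=(L+\eta I)^{-1/2}$ and $Y_e=\Lambda L_e\Lambda$. We check the hypotheses of Lemma \ref{greedy}(ii) with $\beta=O(1/\tau)$.

Clearly $\|\overline Y\|=\|\Lambda L\Lambda\|\leq1$. For $v\in V$, the matrix $\sum_{e:\,v\in A(e)}x_eL_e$ is the Laplacian of a weighted graph whose degrees are at most $\kappa$, by Theorem \ref{fractional}(ii). So $\|\sum_{e:\,v\in A(e)}x_eY_e\|\leq2\kappa/\eta\leq1/\tau$.

It remains to bound $\|Y_e\|$. Let $y$ be a unit vector with at most $2\tau b$ nonzero coordinates, and let $y'=Q^{-1}y$. Then $y=Ly'+P'y'$. Since $\|\Lambda L\|\leq\|L\|^{1/2}\leq\sqrt2$ and the columns of $P'$ have length at most $\sqrt\kappa$,
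$$\|\Lambda y\|_2\leq\sqrt2\,\|y'\|_2+\sqrt{\kappa/\eta}\,\|y'\|_1=O(1).$$
The matrix $L_e$ is supported on at most $2\tau b$ coordinates. It has norm at most $1/\tau$, because the couples of one slot are disjoint. Hence $\|Y_e\|=\|\Lambda L_e^{1/2}\|^2=O(1/\tau)$.

Lemma \ref{greedy}(ii) now gives $b\sum_iL_{e_i}\succeq qL-o(1)(L+\eta I)$. Evaluating these quadratic forms at $\one_X$ proves (iv).
\end{proof}

Fix an outcome for which Claim \ref{events} holds. For $X\subseteq W$ put $g=P\one_X/q$, a function on $U$, and $\theta=\gamma(X)+\eta|X|$. By Claim \ref{events}(ii) we have $0\leq g\leq1+\eta/q$ and
\begin{equation}\label{close}
\|I_Wg-\one_X\|_1\leq\frac{2\gamma(X)+\eta|X|}{q}=O(\theta).
\end{equation}
All estimates below are uniform in $X$. We first show that the expansion of $P$ survives on $W$.

\begin{claim}\label{expansion}
If $X\subseteq W$ and $|X|\leq|W|/2$, then $\gamma(X)=\Omega(n^{-0.2}|X|)$.
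\end{claim}

\begin{proof}
Let $y$ be either $\one_X$ or $g$, so that $\|y\|_\infty=O(1)$ and $\|y\|_2=O(\sqrt{|X|})$. By Claim \ref{events}(iii) and then \eqref{close},
$$\langle y,Pg\rangle=\frac1q\langle y,PI_Wg\rangle+O(\eta|X|)=\frac1q\langle y,P\one_X\rangle+O(\theta)=\langle y,g\rangle+O(\theta).$$
For $y=\one_X$ the left side equals $q\|g\|_2^2$, and the right side is $|X|+O(\theta)$ by \eqref{close}. Combining this with the case $y=g$, we get
$$\|g\|_2^2=\frac{|X|}q+O(\theta),\qquad\langle g,Pg\rangle=\frac{|X|}q+O(\theta).$$
Also $\sum_ug(u)=|X|/q$, since $P$ is doubly stochastic.

We now apply Theorem \ref{fractional}(iii) to $g$. For $\alpha,\alpha'\in[0,c]$ we have $|\alpha-\alpha'|\leq\alpha+\alpha'-2\alpha\alpha'/c$. Hence
$$\sum_{u,u'}P(u,u')|g(u)-g(u')|\leq\frac{2|X|}q-\frac{2\langle g,Pg\rangle}{1+\eta/q}=O(\theta).$$
On the other hand, using $0\leq g\leq2$ and $|X|\leq qn/2$,
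$$\frac1n\sum_{u,u'}|g(u)-g(u')|\geq\frac1{2n}\sum_{u,u'}(g(u)-g(u'))^2=\|g\|_2^2-\frac{|X|^2}{q^2n}\geq\frac{|X|}{2q}-O(\theta).$$
So $\theta=\Omega(n^{-0.2}|X|)$. The claim follows because $\eta=o(n^{-0.2})$.
\end{proof}

Let $\xi=\one_W-\sigma$ and $\xi(X)=\sum_{u\in X}\xi(u)$. By Claim \ref{events}(i) and (ii), $\|\xi\|_\infty=o(1)$ and $\|P\xi\|_\infty\leq2\eta$. Let $X\subseteq W$ with $1\leq|X|\leq|W|/2$. Claim \ref{expansion} shows that $\eta|X|=o(\gamma(X))$. Since $\xi$ is supported on $W$, \eqref{close} gives
$$|\xi(X)|=\Bigl|\langle\xi,\one_X-I_Wg\rangle+\frac1q\langle P\xi,\one_X\rangle\Bigr|\leq o(\theta)+\frac{2\eta|X|}q=o(\gamma(X)).$$
Comparing this with Claim \ref{events}(iv), we obtain
\begin{equation}\label{final}
|\xi(X)|\leq\frac{k(X)}{2\tau}.
\end{equation}
Every slot meets $W$ and $|\mathcal N|=|W|$, so $\xi(W)=0$. Thus neither side of \eqref{final} changes when $X$ is replaced by $W\setminus X$, and \eqref{final} holds for all $X\subseteq W$.

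Finally we verify Hall's condition. Let $X\subseteq W$. If a slot $N$ meets $X$ and has $j$ couples split between $X$ and $W\setminus X$, then $N$ has at least $j$ vertices in $W\setminus X$, and so
$$1\geq\frac{|N\cap X|}{|N\cap W|}+\frac j{2\tau}.$$
Summing over the slots which meet $X$, we find that their number is at least
$$\sum_{u\in X}\sigma(u)+\frac{k(X)}{2\tau}=|X|-\xi(X)+\frac{k(X)}{2\tau}\geq|X|.$$
By Hall's theorem, $W$ is a system of distinct representatives of $\mathcal N$, as required.
\end{proof}

\section{Conclusion}

For $s\geq10$ and $t>(s-1)!$, Theorem \ref{main} and Proposition \ref{example} show that the resilience needed for tiling with $K_{s,t}$ lies between $\Omega(n^{1-1/s})$ and $O(n^{1-1/s}\log^4n)$. The same bounds hold for the error term in the Moon--Moser condition. We have not optimized the power of the logarithm, and we do not know whether any logarithmic factor is needed.

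We also do not obtain the exponent $1-1/s$ when $s<10$. For tiles such as $K_{2,2}$ and $K_{3,3}$, Theorem \ref{main} applies only with the exponent $9/10$, while Proposition \ref{example} gives the lower bounds $1/2$ and $2/3$. The restriction arises in Claim \ref{expansion}, where the expansion supplied by Lemma \ref{connect} has to exceed the sampling error $\eta$. It would be interesting to determine the correct exponents for these small tiles.

More generally, one can ask for which bipartite graphs $H$ resilience $\ex(n,H)n^{-1}\log^{O(1)}n$ forces a tiling. Theorem \ref{main} shows that this is so for every $H$ which attains the bound of Theorem \ref{kst} with $s\geq10$.

\begin{thebibliography}{99}

\bibitem{ABHKP} P. Allen, J. B\"ottcher, H. H\`an, Y. Kohayakawa and Y. Person, Blow-up lemmas for sparse graphs, arXiv:1612.00622.

\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov, Tur\'an numbers of bipartite graphs and related Ramsey-type questions, \emph{Combin. Probab. Comput.} \textbf{12} (2003), 477--494.

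\bibitem{ARS} N. Alon, L. R\'onyai and T. Szab\'o, Norm-graphs: variations and applications, \emph{J. Combin. Theory Ser. B} \textbf{76} (1999), 280--290.

\bibitem{Bu} B. Bukh, Extremal graphs without exponentially small bicliques, \emph{Duke Math. J.} \textbf{173} (2024), 2039--2062.

\bibitem{BZ} A. Bush and Y. Zhao, Minimum degree thresholds for bipartite graph tiling, \emph{J. Graph Theory} \textbf{70} (2012), 92--120.

\bibitem{Ch} V. Chv\'atal, On Hamilton's ideals, \emph{J. Combin. Theory Ser. B} \textbf{12} (1972), 163--168.

\bibitem{CD1} A. Czygrinow and L. DeBiasio, A note on bipartite graph tiling, \emph{SIAM J. Discrete Math.} \textbf{25} (2011), 1477--1489.

\bibitem{CD2} A. Czygrinow and L. DeBiasio, Tiling in bipartite graphs with asymmetric minimum degrees, arXiv:1310.0481.

\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} \textbf{38} (2011), 68--99.

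\bibitem{F} Z. F\"uredi, On a Tur\'an type problem of Erd\H{o}s, \emph{Combinatorica} \textbf{11} (1991), 75--79.

\bibitem{HS} J. Hladk\'y and M. Schacht, Note on bipartite graph tilings, \emph{SIAM J. Discrete Math.} \textbf{24} (2010), 357--362.

\bibitem{KM} P. Keevash and R. Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} \textbf{233} (2015), no. 1098.

\bibitem{KT} F. Knox and A. Treglown, Embedding spanning bipartite graphs of small bandwidth, \emph{Combin. Probab. Comput.} \textbf{22} (2013), 71--96.

\bibitem{KSS} J. Koml\'os, G. N. S\'ark\"ozy and E. Szemer\'edi, Blow-up lemma, \emph{Combinatorica} \textbf{17} (1997), 109--123.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} \textbf{3} (1954), 50--57.

\bibitem{KOT} D. K\"uhn, D. Osthus and A. Treglown, Hamiltonian degree sequences in digraphs, \emph{J. Combin. Theory Ser. B} \textbf{100} (2010), 367--380.

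\bibitem{LMS} S. Letzter, A. Methuku and B. Sudakov, Packing subgraphs in regular graphs, preprint, 2025.

\bibitem{MM} J. Moon and L. Moser, On Hamiltonian bipartite graphs, \emph{Israel J. Math.} \textbf{1} (1963), 163--165.

\bibitem{Si} A. Sinclair, Improved bounds for mixing rates of Markov chains and multicommodity flow, \emph{Combin. Probab. Comput.} \textbf{1} (1992), 351--370.

\bibitem{Sp} J. Spencer, Asymptotic packing via a branching process, \emph{Random Structures Algorithms} \textbf{7} (1995), 167--172.

\bibitem{SS} D. A. Spielman and N. Srivastava, Graph sparsification by effective resistances, \emph{SIAM J. Comput.} \textbf{40} (2011), 1913--1926.

\bibitem{SV} B. Sudakov and V. H. Vu, Local resilience of graphs, \emph{Random Structures Algorithms} \textbf{33} (2008), 409--433.

\bibitem{T} J. A. Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} \textbf{16} (2011), 262--270.

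\bibitem{Z} Y. Zhao, Bipartite graph tiling, \emph{SIAM J. Discrete Math.} \textbf{23} (2009), 888--900.

\end{thebibliography}
\end{document}
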